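\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage[margin=2.6cm]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\RN}{{\mathbb{R}^N}}
\newcommand{\LN}{{\mathbb{L}^{N+1}}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\n}{\nabla}
\newcommand{\e}{\epsilon}
\newcommand{\irn}{\int_{\RN}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1:}}

\title[The Born-Infeld minimizer for distributional charges]{Optimal regularity of the minimizer of the electrostatic Born-Infeld energy for distributional charges}
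\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $u_\rho$ be the minimizer of the electrostatic Born-Infeld energy in $\RN$, $N\ge3$, for a charge $\rho$ which need not be a function or a measure. We prove that $\rho\in B^{\sigma-1}_{q,r}$ implies $\n u_\rho\in B^{\sigma}_{q,r,loc}$, with a linear estimate, for all $0<\sigma<1$, $1<q\le\infty$, $1\le r\le\infty$. For $\rho\in W^{\sigma-1,q}$ the remaining properties of $u_\rho$ are governed by $\theta=\sigma q$. The minimizer solves the Euler-Lagrange equation if $\theta\ge1$, and may fail to do so if $\theta<1$. If $1<\theta<N$, then $(1-|\n u_\rho|^2)^{-1/2}$ is locally integrable with the optimal exponent $\max\{\theta,\theta/(N-\theta)\}$. If $\theta>N$, then $u_\rho$ is strictly spacelike and of class $C^{1,\sigma-N/q}$. No smallness is assumed.
\end{abstract}

\maketitle
\tableofcontents

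\section{Introduction}

In Maxwell's electrostatics the potential of a charge $\rho$ solves $-\Delta u=\rho$, so it has two more derivatives than $\rho$ in any Besov space. The model of Born and Infeld \cite{Born}, designed to give finite energy to point charges, imposes an upper bound on the field. With $\Phi(p):=1-\sqrt{1-|p|^2}$, the potential minimizes
\[
I_\rho(u)=\irn\Phi(\n u)\,dx-\langle\rho,u\rangle\qquad\text{in}\quad \X=\{u\in D^{1,2}(\RN);\ |\n u|_\infty\le1\}.
\]
Here $N\ge3$ and $|\cdot|_q$ is the norm of $L^q(\RN)$. The formal Euler-Lagrange equation
\begin{equation}\label{BI}\tag{$\mathcal{BI}$}
-\dv a(\n u)=\rho\quad\text{in }\RN,\qquad a(p):=D\Phi(p)=\frac{p}{\sqrt{1-|p|^2}},
\end{equation}
prescribes the mean curvature of the graph of $u$ in the Lorentz-Minkowski space $\LN$. Its ellipticity ratio is the square of
\[
w_u:=(1-|\n u|^2)^{-1/2}.
\]

We write $\X^*$ for the space of distributions $\rho=-\dv F$ with $F\in L^1+L^2$, and we set $\langle\rho,\psi\rangle=\int F\cdot\n\psi$ for $\psi\in\X$. This space contains the dual of $D^{1,2}$, the finite measures, and $L^m$ for $1\le m\le 2_*=\frac{2N}{N+2}$. For $\rho\in\X^*$ the direct method gives a unique minimizer $u_\rho\in\X$ (cf.\ \cite{BDP}).

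\begin{definition}
A function $u\in\X$ is a \emph{weak solution} of \eqref{BI} if $|\n u|<1$ a.e., $a(\n u)\in L^1+L^2$, and $\int a(\n u)\cdot\n\psi=\langle\rho,\psi\rangle$ for all $\psi\in\X$.
\end{definition}

By convexity a weak solution coincides with $u_\rho$. The converse is delicate because $\Phi$ is singular on the unit sphere.

Bounded charges were treated by Bartnik and Simon \cite{BS} and, in $\RN$, by Bonheure, d'Avenia and Pomponio \cite{BDP}. Our starting point is the work of Bonheure and Iacopetti \cite[Theorems 1.5 and 1.6]{BI1}. For $\rho\in L^q\cap L^m$, with $q>2N$ and $m\in[1,2_*]$, they proved that $u_\rho\in W^{2,2}_{loc}$. If $\rho$ is also small, they showed that $u_\rho$ is a weak solution of class $C^{1,\alpha}_{loc}$ and is strictly spacelike, that is, $|\n u_\rho|<1$ everywhere. Haarala \cite{Haa} and Bonheure and Iacopetti \cite{BI2} then removed the smallness and reached $q>N$, with $u_\rho\in W^{2,q}_{loc}$ in \cite{BI2}. Byeon, Ikoma, Malchiodi and Mari \cite{BIMM} obtained weak solvability and $W^{2,2}_{loc}$ estimates for $\rho\in L^2_{loc}\cap L^m$, and found a measure $\rho$ for which $u_\rho$ is not a weak solution. Recently De Filippis and Mingione \cite{DM} determined the Lorentz spaces which exclude light segments. They also proved that $w_{u_\rho}\in L^q_{loc}$ for admissible $\rho\in L^q$, $2\le q\le N$, and that $u_\rho\in C^1$ with $|\n u_\rho|_\infty<1$ for $\rho\in L^{N,1}$.

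In these regularity results the charge is a function, at least square integrable in the region under study. The comparison with Poisson's equation suggests the following problem.

\begin{question}\label{q}
How regular is $u_\rho$ when $\rho$ is a distribution of negative order? At which order does $u_\rho$ cease to solve \eqref{BI}?
\end{question}

We answer both parts. Let $B^s_{q,r}$ be the inhomogeneous Besov spaces on $\RN$. We put $W^{\sigma-1,q}:=B^{\sigma-1}_{q,q}$ for $0<\sigma<1$ and $W^{0,q}:=L^q$, and we write $\tau_yg:=g(\cdot+y)-g$. The first theorem says that $u_\rho$ gains two full derivatives, even when it does not solve \eqref{BI}.

\begin{theorem}\label{thm:besov}
Let $0<\sigma<1$, $1<q\le\infty$, $1\le r\le\infty$ and $\rho\in\X^*\cap B^{\sigma-1}_{q,r}$. Then $\n u_\rho\in B^\sigma_{q,r,loc}$, and
\[
\Big\|\Big(2^{k\sigma}\sup_{|y|\le2^{-k}}|\tau_y^2\n u_\rho|_q\Big)_{k\ge0}\Big\|_{\ell^r}\le C(N,\sigma,q,r)\,\|\rho\|_{B^{\sigma-1}_{q,r}}.
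\]
\end{theorem}

For example, $\n u_\rho\in W^{\sigma,1}_{loc}$ for every finite measure $\rho$ and every $\sigma<1$. A transfer of Besov regularity of this type was proved for the $p$-Laplacian by Balci, Diening and Weimar \cite{BDW}.

\begin{theorem}\label{thm:EL}
Let $\rho\in\X^*$. If $\rho\in B^{1/q-1}_{q,\infty}$ for some $q\in(1,\infty)$, or if $\rho\in W^{-1,\infty}$, then $u_\rho$ is a weak solution of \eqref{BI}. In particular this holds if $\rho\in W^{\sigma-1,q}$ with $1<q<\infty$ and $1/q\le\sigma\le1$.
\end{theorem}

For a distribution $f$ and a ball $B$ we set
\[
\|f\|_{-1,B}:=\sup\Big\{|B|^{-1}\langle f,\zeta\rangle;\ \zeta\in C_c^\infty(B),\ \fint_B|\n\zeta|^2\le1\Big\},\qquad \omega_f(t):=\sup_{x\in\RN}\|f\|_{-1,B_t(x)}.
\]

\begin{theorem}\label{thm:boost}
Let $\rho\in\X^*$, $0<\sigma\le1$, $1<q<\infty$ and $\theta:=\sigma q$.
\begin{enumerate}
\item[(i)] If $\rho\in W^{\sigma-1,q}$ and $1<\theta<N$, then $w_{u_\rho}\in L^{\theta^\sharp}_{loc}$, where $\theta^\sharp:=\max\{\theta,\frac{\theta}{N-\theta}\}$.
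\item[(ii)] If $\rho\in W^{\sigma-1,q}$ and $\theta>N$, then $|\n u_\rho|_\infty<1$ and $u_\rho\in C^{1,\sigma-N/q}(\RN)$.
\item[(iii)] If $\int_0^1\omega_\rho(t)\frac{dt}t<\infty$, then $u_\rho$ is a weak solution of class $C^1$ and $|\n u_\rho|_\infty<1$.
\end{enumerate}
\end{theorem}

Already for $\rho\in L^q$, part (i) improves the exponent of \cite{DM} when $N-1<q<N$. Since $\omega_\rho(t)\le Ct\sup_x(\fint_{B_t(x)}\rho^2)^{1/2}$, part (iii) applies to $\rho\in L^{N,1}$. It also applies to the divergence of a Dini continuous field. The exponents above cannot be improved.

\begin{theorem}\label{thm:sharp}
Let $1<q<\infty$, $0\le\sigma\le1$ and $\theta=\sigma q$. In each of the following cases there is a compactly supported finite measure $\rho$ with the stated properties.
\begin{enumerate}
\item[(i)] If $\theta<1$: $\rho\in B^{\sigma-1}_{q,1}$ and $u_\rho$ is not a weak solution of \eqref{BI}.
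\item[(ii)] If $1<\theta<N$ and $b>\theta^\sharp$: $\rho\in W^{\sigma-1,q}$ and $w_{u_\rho}\notin L^b_{loc}$.
\item[(iii)] If $\theta=N$: $\rho\in W^{\sigma-1,q}$ and $u_\rho\notin C^1$.
\end{enumerate}
\end{theorem}

As in \cite{BI1}, our assumptions on $\rho$ are global, and we do not treat their local versions. The endpoints $q=1$ and $\sigma=1$ are not part of Theorem \ref{thm:besov}.

\medskip
The proofs do not use the monotonicity formula of \cite{BS,BI1}. We work on ellipsoids adapted to the induced metric, on which \eqref{BI} belongs to a compact family of equations. A blow-up argument in the spirit of Simon \cite{Si}, based on the theorem of Cheng and Yau \cite{CY}, shows that the graph is almost flat on all such ellipsoids at any scale at which the charge is small.

For Theorem \ref{thm:besov} we truncate each Littlewood-Paley piece of $\rho$ and remove the excess by obstacle problems. The underlying $L^1$ estimate goes back to Brezis and Strauss \cite{BrS}. In the linear setting, an obstacle problem was used in place of the Calder\'on-Zygmund decomposition by Ouyang, Spector and Stockdale \cite{OSS}. We then linearize around the resulting almost flat graph $v$. The error carries a factor $w_v$, which cancels when we return to Euclidean coordinates. Theorem \ref{thm:EL} has an independent proof, by comparison of $u_\rho$ with its $(1-\delta)$-Lipschitz envelope. The examples in Theorem \ref{thm:sharp} elaborate on those of \cite{BIMM}.

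Sect.~2 introduces the adapted coordinates and Sect.~3 contains the flatness estimate. We prove Theorem \ref{thm:besov} in Sect.~4, Theorems \ref{thm:EL} and \ref{thm:boost} in Sect.~5, and Theorem \ref{thm:sharp} in Sect.~6. The Appendix contains a variant of Campanato's lemma.

\section{Minimizers and spacelike graphs in adapted coordinates}

Every $u\in\X$ tends to $0$ at infinity, and $|u|_\infty$ is bounded in terms of $|\n u|_2$ (see \cite[Lemma 2.1]{BDP}). Truncating and mollifying $\psi$, one sees that $\langle\rho,\psi\rangle$ does not depend on the choice of $F$. Hence $u\in\X$ is a weak solution as soon as $a(\n u)\in L^1+L^2$ and \eqref{BI} holds in distributions.

Our a priori estimates concern charges in $\Y:=L^1\cap L^\infty$. We use the following special case of \cite[Theorem 1.3]{Haa}.

\begin{theorem}[Haarala]\label{thm:haa}
If $\rho\in\Y$, then $u_\rho$ is a weak solution, $|\n u_\rho|_\infty<1$, and $\n u_\rho$ is uniformly H\"older continuous in $\RN$.
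\end{theorem}

Given $\rho\in\X^*$, we mollify it at scale $1/n$ and multiply by a cut-off $\chi(\cdot/R_n)$, obtaining $\rho_n\in C_c^\infty$. The mollified charge lies in $(D^{1,2})^*$. On this space multiplication by $\chi(\cdot/R)$ is uniformly bounded, by Hardy's inequality, and so tends strongly to the identity. Thus, for $R_n$ large, $\rho-\rho_n$ is the divergence of a field tending to $0$ in $L^1+L^2$. Since $\Phi(p)-|p|^2/2$ is convex, minimality gives $|\n(u_\rho-u_{\rho_n})|_2^2\le\langle\rho-\rho_n,u_\rho-u_{\rho_n}\rangle$. Therefore
\begin{equation}\label{approx}
\n u_{\rho_n}\to\n u_\rho\ \text{ in }L^2,\qquad \|\rho_n\|\le C\|\rho\|,\qquad \omega_{\rho_n}\le C\omega_\rho\ \text{ on }(0,1],
\end{equation}
where $\|\cdot\|$ is any fixed Lebesgue or Besov norm.

We fix real even Schwartz functions $\varphi_0$ and $\varphi_j=2^{jN}\varphi(2^j\cdot)$, $j\ge1$, with $\hat\varphi_0$ supported in a ball, $\hat\varphi$ supported in an annulus, and $\sum_j\hat\varphi_j^2=1$. Then (see \cite{Tr})
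\begin{equation}\label{LP}
\rho=\sum_{j\ge0}2^j\varphi_j*F_j,\qquad F_j:=2^{-j}\varphi_j*\rho,\qquad \|\rho\|_{B^{\sigma-1}_{q,r}}=\big\|(2^{j\sigma}|F_j|_q)_j\big\|_{\ell^r}.
\end{equation}
For $j\ge1$ we have $2^j\varphi_j=-\dv\Psi_j$ with $|\Psi_j|_1\le C$. We also note that, by Poincar\'e's inequality,
\begin{equation}\label{omega}
\omega_{f-\dv G}(t)\le Ct|f|_\infty+|G|_\infty .
\end{equation}

\medskip
Now let $v\in C^1(\RN)$ with $|\n v|<1$, let $x_0\in\RN$ and $R>0$. Put
\[
p=\n v(x_0),\qquad W=w_v(x_0),\qquad L=I+\tfrac{W^2}{W+1}\,p\otimes p .
\]
The map $L$ stretches the direction of $p$ by the factor $W$, so $\|L^{-1}\|\le1$. The metric induced by $\LN$ on the graph is $g_x(e)=|e|^2-(\n v(x)\cdot e)^2$, and $g_{x_0}(e)=|L^{-1}e|^2$. We consider the ellipsoid
\[
\E_R(x_0):=x_0+RLB_1=\{x;\ g_{x_0}(x-x_0)<R^2\},\qquad |\E_R(x_0)|=WR^N|B_1|.
\]
The \emph{chart at $(x_0,R)$} is the change of variables
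\begin{equation}\label{chart}
x=x_0+RLz,\qquad \tilde v(z)=\frac WR\big(v(x)-v(x_0)-p\cdot(x-x_0)\big),\qquad\tilde\rho(z)=R\rho(x).
\end{equation}
With $\xi=\n\tilde v(z)$, a direct computation gives
\begin{equation}\label{grad}
\n v(x)=p+W^{-1}L^{-1}\xi,\qquad 1-|\n v(x)|^2=W^{-2}\big((1-p\cdot\xi)^2-|\xi|^2\big).
\end{equation}
Accordingly, on the convex set $\mathcal D_p=\{|\xi|<1-p\cdot\xi\}\supset B_{1/2}$ we define the convex function
\[
\Phi_p(\xi):=1-p\cdot\xi-\sqrt{(1-p\cdot\xi)^2-|\xi|^2},\qquad a_p:=D\Phi_p .
\]
Then
\begin{equation}\label{ap}
a_p(\xi)=L^{-1}a(p+W^{-1}L^{-1}\xi)-p,
\end{equation}
and \eqref{BI} becomes $-\dv a_p(\n\tilde v)=\tilde\rho$. The advantage is that $\Phi_p(\xi)$ is smooth on the compact set $\{|p|\le1,\ |\xi|\le\frac14\}$, with $a_p(0)=0$ and $Da_p(0)=I$. We fix $\eta_0=\eta_0(N)\in(0,\frac1{16}]$ such that
\begin{equation}\label{eta0}
\|Da_p(\xi)-I\|\le\min\{\delta_0,\tfrac12\}\qquad\text{for }|p|\le1,\ |\xi|\le2\eta_0,
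\end{equation}
where $\delta_0$ is the constant of Lemma \ref{lem:camp}.

Geometrically, $\iota(z)=(Lz,p\cdot Lz)$ is an isometry of $\RN$ onto the tangent plane at $X_0=(x_0,v(x_0))$, the unit normal there is $\nu=W(p,1)$, and $\nu-\iota(p)=(0,1/W)$. Hence the graph is parametrized by
\begin{equation}\label{param}
z\longmapsto X_0+R\big[\iota\big(z-\tilde v(z)p\big)+\tilde v(z)\nu\big].
\end{equation}
In the Lorentz frame $(\iota,\nu)$ its normal is proportional to $(\xi,1-p\cdot\xi)$, and its metric is $R^2\big(|e-(\xi\cdot e)p|^2-(\xi\cdot e)^2\big)$.

\begin{definition}
Let $0<\eta\le\eta_0$. We call $v$ \emph{$\eta$-flat at scale $R$} if, for every $x_0\in\RN$, the chart at $(x_0,R)$ satisfies $|\n\tilde v|\le\eta$ in $B_1$.
\end{definition}

If $v$ is $\eta$-flat at scale $R$, the formulas above give
\begin{equation}\label{slow}
\tfrac12g_{x_0}\le g_x\le2g_{x_0},\qquad w_v(x_0)\le(1+\eta)\,w_v(x)\qquad\text{for }x\in\E_R(x_0).
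\end{equation}
Letting $z\to p/|p|$ in \eqref{chart} we find $RW|p|\le\osc v+R\eta$, and so
\begin{equation}\label{wbound}
|w_v|_\infty\le2+R^{-1}\osc v .
\end{equation}

\begin{lemma}\label{lem:omega}
In any chart, $\omega_{\tilde\rho}(t)\le C(N)\,\omega_\rho(Rt)$ for all $t>0$.
\end{lemma}

\begin{proof}
Let $B$ be a ball of radius $t$ and $\zeta\in C_c^\infty(B)$ with $\fint_B|\n\zeta|^2\le1$. The function $\hat\zeta(x)=R\zeta(z)$ is supported in an ellipsoid $\E$ whose semiaxes are at least $Rt$. It satisfies $\fint_\E|\n\hat\zeta|^2\le1$ and $\fint_\E\hat\zeta^2\le C(Rt)^2$. Take a partition of unity $(\chi_i)$ subordinate to balls $B^i$ of radius $Rt$ with bounded overlap, with $|\n\chi_i|\le C/(Rt)$. The balls meeting $\E$ have total volume at most $C|\E|$. Hence
\[
|B|^{-1}\langle\tilde\rho,\zeta\rangle=|\E|^{-1}\langle\rho,\hat\zeta\rangle\le|\E|^{-1}\omega_\rho(Rt)\sum_i|B^i|^{1/2}|\n(\chi_i\hat\zeta)|_2\le C\omega_\rho(Rt).\qedhere
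\]
\end{proof}

\begin{lemma}\label{lem:rem}
If $|p|<1$, $|\xi|\le\eta_0$ and $\xi'\in\mathcal D_p$, then
\[
|a_p(\xi')-a_p(\xi)-Da_p(\xi)(\xi'-\xi)|\le C(N)\,\big(a_p(\xi')-a_p(\xi)\big)\cdot(\xi'-\xi).
\]
\end{lemma}

\begin{proof}
Call $b$ the scalar product on the right. If $|\xi'-\xi|\le\eta_0$, then $b\ge\frac12|\xi'-\xi|^2$ and Taylor's formula applies. Otherwise, monotonicity along the segment gives $b\ge\frac{\eta_0}2|\xi'-\xi|\ge\eta_0^2/2$, and it remains to bound $|a_p(\xi')|$. For $|e|=\eta_0$, the inequality $(a_p(\xi')-a_p(\xi+e))\cdot(\xi'-\xi-e)\ge0$ yields $a_p(\xi')\cdot e\le b+C|\xi'-\xi|\le Cb$.
\end{proof}

\section{A flatness estimate}

Suppose that $\rho\in\Y$ and that $v=u_\rho$ is $\eta_0$-flat at scale $R$. In any chart at this scale we have $\Delta\tilde v=-\tilde\rho+\dv(\n\tilde v-a_p(\n\tilde v))$, and $\xi\mapsto\xi-a_p(\xi)$ is $\delta_0$-Lipschitz for $|\xi|\le\eta_0$. By Lemma \ref{lem:omega} we may apply Lemma \ref{lem:camp} with $k=1$, $A=I$ and $m(t)=C\omega_\rho(Rt)$. Thus, for $z,z'\in B_{1/2}$ with $|z-z'|\le s\le1$,
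\begin{equation}\label{mod}
|\n\tilde v(z)-\n\tilde v(z')|\le Cs^{3/4}+C\int_0^1\min\{1,(s/t)^{3/4}\}\,\omega_\rho(Rt)\,\frac{dt}t .
\end{equation}
We now show that flatness follows from a condition on $\rho$ alone.

\begin{proposition}\label{prop:flat}
For each $\eta\in(0,\eta_0]$ there is $\e_*=\e_*(N,\eta)>0$ with the following property. If $\rho\in\Y$, $R>0$ and $\int_0^R\omega_\rho(t)\frac{dt}t\le\e_*$, then $u_\rho$ is $\eta$-flat at scale $R$.
\end{proposition}

\begin{proof}
By Theorem \ref{thm:haa}, $u_\rho$ is $\eta$-flat at some positive scale. If it is not so at scale $R$, there is a largest such scale $R_*<R$. We normalize $R_*=1$ by passing to $u_\rho(R_*\cdot)/R_*$, which replaces $\omega_\rho(t)$ by $\omega_\rho(R_*t)$. So, if the statement fails, there are $\rho_n\in\Y$ with
\[
d_n:=\int_0^1\omega_{\rho_n}(t)\,\frac{dt}t\to0
\]
such that $v_n=u_{\rho_n}$ is $\eta$-flat at scale $1$ but not at scale $2$. Choose $x_n$ such that the chart $\tilde v_n$ at $(x_n,1)$ satisfies $\sup_{B_2}|\n\tilde v_n|>\eta$, and put $p_n=\n v_n(x_n)$.

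\step{1} Compactness. Let $M_n$ be the graph of $v_n$, written in the Lorentz frame $(\iota,\nu)$ centred at $(x_n,v_n(x_n))$. It is complete, because $|\n v_n|_\infty<1$. Its projection to $\RN$ is a local diffeomorphism which does not decrease lengths, hence a diffeomorphism. So $M_n$ is the graph of some $f_n\in C^1(\RN)$ with $|\n f_n|<1$, $f_n(0)=0$ and $\n f_n(0)=0$.

Let $|y-y'|\le\frac14$. The points of $M_n$ above $y$ and $y'$ have intrinsic distance at most $|y-y'|$. By \eqref{slow}, in the chart of scale $1$ centred at the first point, the second has a coordinate $z$ with $|z|\le\sqrt2|y-y'|$. The hyperbolic distance between the two unit normals is $\operatorname{artanh}\frac{|\xi|}{1-p\cdot\xi}\le2|\xi|$, where $\xi=\n\tilde v(z)$. By \eqref{mod} it is at most $C(|y-y'|^{3/4}+d_n)$. Thus the normals are locally bounded and asymptotically equicontinuous. Up to a subsequence, $f_n\to f$ in $C^1_{loc}(\RN)$, with $|\n f|<1$ everywhere.

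\step{2} The graph of $f$ is smooth and has zero mean curvature. Fix $y$ and take the charts centred at the points of $M_n$ above $y$. The normals at these points converge. So, along a subsequence, the Lorentz frames converge, the slopes tend to some $p$ with $|p|\le1$, and by \eqref{mod} the chart functions converge in $C^1(B_{1/2})$ to some $\tilde v$. Since $\|\tilde\rho_n\|_{-1,B_{1/2}}\le Cd_n$, we get $\dv a_p(\n\tilde v)=0$, and $\tilde v$ is smooth by \eqref{eta0} and elliptic regularity.

Near the point above $y$, the graph of $f$ is parametrized by \eqref{param}, with area element $1-p\cdot\n\tilde v-\Phi_p(\n\tilde v)$. Its area is therefore stationary under variations in the direction $(-p,1)$. This direction is transversal, as its Lorentz product with $(\xi,1-p\cdot\xi)$ is $-1$. Hence the mean curvature vanishes.

\step{3} Conclusion. By \cite{CY}, an entire strictly spacelike graph with zero mean curvature is a hyperplane. Hence $f=0$. By \eqref{param},
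\[
\tilde v_n(z)=f_n\big(z-\tilde v_n(z)p_n\big),\qquad (1+p_n\cdot\n f_n)\,\n\tilde v_n=\n f_n .
\]
At a point of $B_2$ where $|\tilde v_n|\le1$, we get $|\tilde v_n|\le\sup_{B_3}|f_n|\to0$. Since $\tilde v_n(0)=0$ and $B_2$ is connected, this holds in all of $B_2$ for large $n$. The second identity then gives $\n\tilde v_n\to0$ uniformly in $B_2$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:cpt}
Let $\rho_n\in\Y$ satisfy $\sup_n|u_{\rho_n}|_\infty<\infty$ and $\omega_{\rho_n}\le\omega$ on $(0,1]$, where $\int_0^1\omega(t)\frac{dt}t<\infty$. Then $\sup_n|\n u_{\rho_n}|_\infty<1$, and the gradients $\n u_{\rho_n}$ are equicontinuous.
\end{corollary}

\begin{proof}
All the $u_{\rho_n}$ are $\eta_0$-flat at one scale $R\le1$. Apply \eqref{wbound}, \eqref{mod} and \eqref{grad}.
\end{proof}

\section{Besov regularity of the minimizer}

The following lemma replaces an integrable part of the charge by a bounded one, and changes the minimizer only on a set of controlled measure.

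\begin{lemma}\label{lem:obst}
Let $\rho,\rho'\in\Y$ and $\kappa>0$. There is $\mu\in\Y$ with $|\mu|\le\kappa$ such that $v=u_{\rho'+\mu}$ satisfies
\[
\mu\,(u_\rho-v)=\kappa|u_\rho-v|\quad\text{a.e.},\qquad \kappa\,|\{v\ne u_\rho\}|\le|\mu|_1\le|\rho-\rho'|_1 .
\]
\end{lemma}

\begin{proof}
Write $u=u_\rho$. Let $\beta_\delta$ be odd, Lipschitz and nondecreasing, equal to $0$ on $[0,\delta]$ and to $1$ on $[2\delta,\infty)$. Let $\Gamma_\delta$ be its primitive vanishing at $0$. Let $v_\delta$ minimize $I_{\rho'}(v)+\kappa\int\Gamma_\delta(u-v)$ in $\X$, and put $\mu_\delta=\kappa\beta_\delta(u-v_\delta)$, which has compact support. The second term of the functional is differentiable along segments in $\X$ and the first is convex. Hence $v_\delta=u_{\rho'+\mu_\delta}$.

We test the difference of the equations of $u$ and $v_\delta$ with $\beta_{\delta/2}(u-v_\delta)$. As $a$ is monotone,
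\[
|\mu_\delta|_1=\irn\mu_\delta\,\beta_{\delta/2}(u-v_\delta)\le\irn(\rho-\rho')\,\beta_{\delta/2}(u-v_\delta)\le|\rho-\rho'|_1 .
\]
So $\rho'+\mu_\delta$ is bounded in $\Y$, and $v_\delta$ is bounded in $\X$. By \eqref{omega} and Corollary \ref{cor:cpt}, along a sequence $\delta\to0$ we have $\mu_\delta\to\mu$ weakly$^*$ in $L^\infty$ and $v_\delta\to v$ in $C^1_{loc}$, with $v\in\X$ and $|\n v|_\infty<1$. The equation passes to the limit, so $v=u_{\rho'+\mu}$. On compact subsets of $\{u\ne v\}$ we eventually have $\mu_\delta=\kappa\operatorname{sign}(u-v)$, and the assertions follow.
\end{proof}

The main step is a weak-type estimate at a fixed scale $h$ and a fixed height $\e$.

\begin{proposition}\label{prop:weak}
Let $0<\alpha<\frac12$ and $h,\e>0$. Let $\rho=f+f_0-\dv G$, where $f,f_0,|G|,\dv G\in\Y$ and
\begin{equation}\label{good}
\omega_f(t)\le\e\big(t/h+(t/h)^\alpha\big)\qquad\text{for all }t>0.
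\end{equation}
Then, for $|y|\le h$ and with $C=C(N,\alpha)$,
\[
\big|\{|\tau_y^2\n u_\rho|>C\e\}\big|\le\frac C\e\big(h|f_0|_1+|G|_1\big).
\]
\end{proposition}

\begin{proof}
Let $c=c(N,\alpha)\in(0,1)$ be a small constant, fixed in Step 2. Since $|\tau_y^2\n u_\rho|\le4$, we may assume $\e\le c/8$. We set
\[
R=ch/\e,\qquad s=h/R=\e/c\le\tfrac18,\qquad \kappa=\e^{3/2}/h .
\]

\step{1} Two comparison functions. Lemma \ref{lem:obst} gives $\mu_0$, with $|\mu_0|\le\e/h$, such that $u:=u_{f+\mu_0-\dv G}$ equals $u_\rho$ outside a set of measure at most $h|f_0|_1/\e$. The gradients agree a.e.\ where the functions do, so it suffices to prove
\begin{equation}\label{goal}
|\{|\tau_y^2\n u|>C\e\}|\le C|G|_1/\e .
\end{equation}
A second application of the lemma gives $\mu$, with $|\mu|\le\kappa$, such that $v:=u_{f+\mu_0+\mu}$ and $\phi:=u-v$ satisfy $\mu\phi=\kappa|\phi|$. Put $\mathcal B=(a(\n u)-a(\n v))\cdot\n\phi\ge0$. Testing the two equations with $\phi$ we obtain
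\begin{equation}\label{energy}
\irn(\mathcal B+\kappa|\phi|)=\irn G\cdot\n\phi\le2|G|_1 .
\end{equation}

\step{2} We have $|\tau_y^2\n v|\le C\e$ in $\RN$. By \eqref{good} and \eqref{omega}, the charge $\rho'=f+\mu_0+\mu$ satisfies
\[
\omega_{\rho'}(Rt)\le Cc\,(t+s^{1-\alpha}t^\alpha).
\]
For $c$ small, Proposition \ref{prop:flat} shows that $v$ is $\eta_0$-flat at scale $2R$. Take the chart at $(x_0,R)$, with $x_0$ arbitrary. By \eqref{mod}, used at scale $2R$, the gradient $\n\tilde v$ has in $B_1$ the modulus of continuity
\[
\varpi(t)=C(t^{3/4}+s^{1-\alpha}t^\alpha).
\]
Given $B_t(z)\subset B_1$, let $A_0=Da_p(\n\tilde v(z))$. Taylor's formula and Lemma \ref{lem:omega} give
\[
\|\dv(A_0\n\tilde v)\|_{-1,B_t(z)}\le C\omega_{\rho'}(Rt)+C\varpi(t)^2\le C(t+s^{1-\alpha}t^\alpha).
\]
Put $\hat y=R^{-1}L^{-1}y$, so that $|\hat y|\le s$. Lemma \ref{lem:camp} with $k=2$ yields $|\tau^2_{\hat y}\n\tilde v(0)|\le Cs$. By \eqref{grad}, $|\tau_y^2\n v(x_0)|\le C\e$.

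\step{3} For a suitable $C_1=C_1(N,\alpha)$, the set $S=\{|\tau_y\n\phi|>C_1\e\}$ satisfies
\begin{equation}\label{local}
|S\cap\E_{R/4}(x_0)|\le\frac C\e\int_{\E_R(x_0)}\big(|G|+\mathcal B+\kappa|\phi|\big)\,dx\qquad\text{for all }x_0,
\end{equation}
where the ellipsoids are those of $v$.

We keep the chart of Step 2 and set $\tilde\phi(z)=W\phi(x)/R$, $\tilde\mu(z)=R\mu(x)$ and $A=Da_p(\n\tilde v)$. The matrix $A$ is symmetric, $\frac12I\le A\le2I$, and it has modulus of continuity $C\varpi(t)\le Ct^\alpha$ in $B_1$. Subtracting the equations we find
\[
\dv(A\n\tilde\phi)=\dv H+\tilde\mu,\qquad H=L^{-1}G-\big[a_p(\n\tilde v+\n\tilde\phi)-a_p(\n\tilde v)-A\n\tilde\phi\big].
\]
By \eqref{ap} we have $(a_p(\n\tilde v+\n\tilde\phi)-a_p(\n\tilde v))\cdot\n\tilde\phi=W\mathcal B$. Lemma \ref{lem:rem} and the choice of $R$ and $\kappa$ then give, in $B_1$,
\begin{equation}\label{sizes}
|H|\le|G|+CW\mathcal B,\qquad|\tilde\mu|\le\e^{1/2},\qquad\e^{1/2}|\tilde\phi|\le CW\kappa|\phi| .
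\end{equation}

Write $\tilde\phi=\phi_1+\phi_2$, where $\phi_1\in H^1_0(B_1)$ solves $\dv(A\n\phi_1)=\dv H$. For the Dirichlet problem in a ball with H\"older continuous coefficients one has
\begin{equation}\label{w11}
\sup_{\lambda>0}\lambda\,|\{z\in B_1;\ |\n\phi_1|>\lambda\}|+\|\phi_1\|_{L^1(B_1)}\le C\|H\|_{L^1(B_1)},
\end{equation}
where $C$ depends only on $N$, $\alpha$, the ellipticity and the H\"older norm of $A$. The first bound is the global weak type-$(1,1)$ estimate of \cite{DEK}. The second is dual to the global gradient bound of \cite[Theorem 8.33]{GT}.

The function $\phi_2$ solves $\dv(A\n\phi_2)=\tilde\mu$. By interior Schauder estimates, $|\n\phi_2|\le C\Lambda$ in $B_{3/4}$, where $\Lambda=\|\phi_2\|_{L^1(B_1)}+\e^{1/2}$. Freezing $A$ at the centre of each ball, we apply Lemma \ref{lem:camp}, rescaled to $B_{3/4}$, with $k=1$ and $m=C\Lambda\varpi$. This gives
\[
|\tau_{\hat y}\n\phi_2|\le C\Lambda s^{3/4}\log(1/s)\le C\e+C\e^{1/2}\|\phi_2\|_{L^1(B_1)}\qquad\text{in }B_{1/4}.
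\]

Now $\n\phi=W^{-1}L^{-1}\n\tilde\phi$. So, if $z\in B_{1/4}$ corresponds to a point of $S$, then $|\tau_{\hat y}\n\tilde\phi(z)|>C_1W\e$. For $C_1$ large, one of the numbers $|\n\phi_1(z)|$, $|\n\phi_1(z+\hat y)|$, $\e^{1/2}\|\phi_2\|_{L^1(B_1)}$ must then exceed $W\e$. By \eqref{w11}, the set of such $z$ has measure at most
\[
\frac{C}{W\e}\int_{B_1}\big(|H|+\e^{1/2}|\tilde\phi|\big)\,dz .
\]
When we insert \eqref{sizes} the factors $W$ cancel, and changing variables gives \eqref{local}.

\step{4} Conclusion. By \eqref{slow}, if $x\in\E_R(x_0)$ then $x_0\in\E_{2R}(x)$, and $|\E_R(x)|$ is comparable to $|\E_R(x_0)|$. Likewise, if $x_0\in\E_{R/8}(x)$ then $x\in\E_{R/4}(x_0)$. We integrate \eqref{local} with respect to $dx_0/|\E_R(x_0)|$ and use Fubini's theorem and \eqref{energy}. The result is $|S|\le C|G|_1/\e$. Outside $S\cup(S-y)$ we have $|\tau_y^2\n\phi|\le2C_1\e$, so \eqref{goal} follows from Step 2.
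\end{proof}

We next describe how the charge is split. Let $\rho\in C_c^\infty$, let $F_j$ be as in \eqref{LP}, and let $0<\alpha<\frac12$. Given $k\ge0$, $h=2^{-k}$ and $\e>0$, we put
\begin{equation}\label{split}
b_m=\begin{cases}2^{-\alpha m},&m>0,\\ 2^{-(1-\alpha)m},&m\le0,\end{cases}\qquad F_j'=F_j\mathbf 1_{\{|F_j|>\e b_{j-k}\}},\qquad f=\sum_{j\ge0}2^j\varphi_j*(F_j-F_j').
\end{equation}
The series converges in $\Y$. By \eqref{omega},
\begin{equation}\label{good2}
\omega_f(t)\le C\e\sum_{j\le k}2^jt\,b_{j-k}+C\e\sum_{j>k}\min\{2^jt,1\}\,b_{j-k}\le C\e\big(t/h+(t/h)^\alpha\big).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:besov}]
By \eqref{approx} and Fatou's lemma we may assume $\rho\in C_c^\infty$. Fix $0<\alpha<\min\{\sigma,1-\sigma\}$, $k\ge0$ and $|y|\le h=2^{-k}$. For each $\e>0$ we have $\rho=f+f_0-\dv G$, with $f$ as in \eqref{split} and
\[
f_0=\sum_{j\le k}2^j\varphi_j*F_j',\qquad G=\sum_{j>k}\Psi_j*F'_j .
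\]
Since $\min\{2^m,1\}\le b_m^{-1}$, Proposition \ref{prop:weak} and \eqref{good2} give
\[
|\{|\tau_y^2\n u_\rho|>C\e\}|\le\frac C\e\sum_{j\ge0}b_{j-k}^{-1}\int_{\{|F_j|>\e b_{j-k}\}}|F_j|\,dx .
\]
If $q<\infty$, we multiply by $\e^{q-1}$ and integrate over $\e\in(0,\infty)$. As $q>1$, we get $|\tau_y^2\n u_\rho|_q^q\le C\sum_jb_{j-k}^{-q}|F_j|_q^q$. If $q=\infty$, we take $\e=\sup_jb_{j-k}^{-1}|F_j|_\infty$, for which the right-hand side vanishes. In both cases
\[
2^{k\sigma}\sup_{|y|\le2^{-k}}|\tau_y^2\n u_\rho|_q\le C\sum_{j\ge0}\frac{2^{-(j-k)\sigma}}{b_{j-k}}\;2^{j\sigma}|F_j|_q .
\]
The sequence $(2^{-m\sigma}/b_m)_{m\in\mathbb Z}$ is summable by the choice of $\alpha$, so Young's inequality gives the estimate. Since $\n u_\rho$ is bounded, the characterization of Besov spaces by differences \cite{Tr} shows that $\n u_\rho\in B^\sigma_{q,r,loc}$.
\end{proof}

\section{Validity of the Euler-Lagrange equation and size of the gradient}

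We begin with a property of Lipschitz envelopes which does not involve the equation.

\begin{lemma}\label{lem:env}
Let $u\in\X$ and $0<\delta<\frac1{8N}$. Set
\[
u^\delta(x)=\min_{y\in\RN}\{u(y)+(1-\delta)|x-y|\},\qquad\phi=u-u^\delta,\qquad E=\{\phi>0\}.
\]
Then $u^\delta/(1-\delta)\in\X$, $0\le\phi\le2\delta\osc u$, and
\[
\int_E\big(1-|\n u|^2+|\n\phi|^2\big)\le2N\delta|E|,\qquad|E|\le2\,|\{1-|\n u|^2\le4N\delta\}|<\infty .
\]
\end{lemma}

\begin{proof}
If $y$ attains the minimum at $x$, then $|x-y|\le2\osc u$ and $\phi(x)\le\delta|x-y|$. This gives the bound on $\phi$, and shows that $\phi\to0$ at infinity. At $x\in E$, the function $u^\delta$ is touched from above by a cone of slope $1-\delta$ whose vertex is at distance at least $\phi(x)/\delta$. Hence $u^\delta$ is locally semiconcave in the open set $E$, with $|\n u^\delta|=1-\delta$ a.e.\ and $\Delta u^\delta\le(N-1)\delta/\phi$ in distributions.

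For $t>0$ we test this inequality with $(\phi-t)_+$. On the bounded set $E^t=\{\phi>t\}$ we get $-\int_{E^t}\n u^\delta\cdot\n\phi\le(N-1)\delta|E^t|$. Therefore
\[
\int_{E^t}\big(1-|\n u|^2+|\n\phi|^2\big)=\int_{E^t}\big(1-(1-\delta)^2-2\n u^\delta\cdot\n\phi\big)\le2N\delta|E^t|.
\]
By Chebyshev's inequality, at least half of $E^t$ lies in $\{1-|\n u|^2\le4N\delta\}$. This set has finite measure because $\n u\in L^2$. Letting $t\to0$ we obtain both inequalities. They imply $\phi\in H^1(\RN)$, so $u^\delta/(1-\delta)\in\X$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:EL}]
Write $u=u_\rho$ and $w=w_u$.

\step{1} The defect in the equation (cf.\ \cite[Proposition 2.7]{BDP}). For $\psi\in\X$, the quotients $t^{-1}[\Phi(\n u)-\Phi(\n u+t\n(\psi-u))]$ increase as $t\downarrow0$. By minimality their integrals are at most $\langle\rho,u-\psi\rangle$. Monotone convergence with $\psi=0$ gives $|\n u|<1$ a.e.\ and $w|\n u|^2\in L^1$, so $a(\n u)\in L^1+L^2$. For general $\psi\in\X$ it gives
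\[
D(\psi):=\langle\rho,\psi\rangle-\irn a(\n u)\cdot\n\psi\ \le\ D(u).
\]
Since $D$ is linear and $\X=-\X$, it is enough to prove $D(u)\le0$.

\step{2} Comparison with the envelope. With the notation of Lemma \ref{lem:env}, set $\lambda=\delta^{-1/2}$ and $\e_\delta=\lambda|E|$. Since $w$ is integrable on $\{w\ge2\}$,
\[
\e_\delta\le2\lambda\,|\{w\ge\lambda/(2\sqrt N)\}|\to0\qquad\text{as }\delta\to0.
\]
Step 1 gives $D(u^\delta)\le(1-\delta)D(u)$, that is, $\delta D(u)\le D(\phi)$. Moreover
\[
2a(\n u)\cdot\n\phi=w\big(|\n u|^2-|\n u^\delta|^2+|\n\phi|^2\big)\ge-w^{-1}\qquad\text{in }E,
\]
and $\int_Ew^{-1}\le(2N\delta)^{1/2}|E|$ by the lemma and H\"older's inequality. Hence
\begin{equation}\label{defect}
D(u)\le\langle\rho,\phi/\delta\rangle+C\e_\delta .
\end{equation}

\step{3} The pairing in \eqref{defect} tends to zero. It suffices to estimate $\langle\rho,\psi\rangle$ for the compactly supported functions $\psi=(\phi-t)_+/\delta$, uniformly in $t>0$. By the lemma,
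\[
|\psi|_\infty\le C,\qquad|\{\psi\ne0\}|\le\e_\delta/\lambda,\qquad|\n\psi|_2^2\le C\e_\delta\lambda .
\]
In particular $\|\psi\|_{W^{1,1}}\le C\e_\delta$, which settles the case $\rho\in W^{-1,\infty}$.

Let now $\rho\in B^{1/q-1}_{q,\infty}$, and let $q'$ be the conjugate exponent. For all $j$ we have $|\varphi_j*\psi|_{q'}\le C(\e_\delta/\lambda)^{1/q'}$. For $2^j>\lambda$ we use instead
\begin{align*}
|\varphi_j*\psi|_{q'}&\le C2^{-j}|\n\psi|_{q'}\le C(2^{-j}\lambda)(\e_\delta/\lambda)^{1/q'}&&\text{if }q'\le2,\\
|\varphi_j*\psi|_{q'}&\le C(2^{-j}|\n\psi|_2)^{2/q'}\le C(2^{-j}\lambda)^{2/q'}(\e_\delta/\lambda)^{1/q'}&&\text{if }q'>2.
\end{align*}
Since $|\varphi_j*\rho|_q\le C2^{j/q'}$ and $1/q'<\min\{1,2/q'\}$, we conclude that
\[
|\langle\rho,\psi\rangle|\le\sum_j|\varphi_j*\rho|_q\,|\varphi_j*\psi|_{q'}\le C\e_\delta^{1/q'}.
\]
Letting $\delta\to0$ in \eqref{defect} gives $D(u)\le0$.
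\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:boost}]
Part (iii) follows from \eqref{approx} and Corollary \ref{cor:cpt}. In part (ii) we have $\rho\in B^{\beta-1}_{\infty,\infty}$ with $\beta=\sigma-N/q\in(0,1)$. By \eqref{LP} and \eqref{omega}, $\omega_\rho(t)\le C\sum_j\min\{2^jt,1\}2^{-j\beta}\le Ct^\beta$ for $t\le1$. So (iii) applies, and Theorem \ref{thm:besov} with $q=r=\infty$ gives $\n u_\rho\in C^{0,\beta}(\RN)$.

We turn to (i). By \eqref{approx} and Fatou's lemma, it suffices to take $\rho\in C_c^\infty$ and $u=u_\rho$, and to prove
\begin{equation}\label{wgoal}
\int_{\{w_u>C\}}w_u^{\theta^\sharp}\,dx\le C,
\end{equation}
with $C$ depending only on $N,\sigma,q$ and on bounds for $\|\rho\|_{W^{\sigma-1,q}}$ and $|u|_\infty$. Let $\eta=\min\{\eta_0,2^{N-\theta}-1\}$.

\step{1} For each $k\ge0$ there is $v_k\in\X\cap C^1$, $\eta$-flat at scale $2^{-k}$, such that the sets $E_k=\{v_k\ne u\}$ satisfy
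\begin{equation}\label{Ek}
\sum_{k\ge0}2^{k\theta}|E_k|\le C.
\end{equation}
Let $\e>0$ be a small constant. If $\sigma=1$, put $f^k=\rho\mathbf 1_{\{|\rho|\le\e2^k\}}$. Then $\sum_k2^{k(\theta-1)}|\rho-f^k|_1\le C|\rho|_q^q$. If $\sigma<1$, let $f^k$ be the function $f$ of \eqref{split}, with $\alpha(q-1)<\min\{\theta-1,q-\theta\}$. Since $|F'_j|_1\le(\e b_{j-k})^{1-q}|F_j|_q^q$, we get
\[
\sum_k2^{k(\theta-1)}|\rho-f^k|_1\le C\sum_j2^{j\theta}|F_j|_q^q\sum_{m\in\mathbb Z}2^{m(1-\theta)}b_m^{1-q}\le C\|\rho\|^q_{W^{\sigma-1,q}}.
\]
Let $v_k$ be given by Lemma \ref{lem:obst} with $\rho'=f^k$ and $\kappa=\e2^k$. Then \eqref{Ek} holds. If $\e$ is small enough, flatness follows from \eqref{omega}, \eqref{good2} and Proposition \ref{prop:flat}.

\step{2} The numbers $W_k=|w_{v_k}|_\infty$ satisfy $W_k\le C2^{k\min\{1,N-\theta\}}=C2^{k\theta/\theta^\sharp}$.

As $u-v_k$ is $2$-Lipschitz, $|u-v_k|_\infty\le C|E_k|^{1/N}\le C$. So \eqref{wbound} gives $W_k\le C2^k$. Next let $k\ge1$ and $x_0\in\RN$. The ellipsoid $\E_{2^{-k}}(x_0)$ of $v_k$ has measure $w_{v_k}(x_0)2^{-kN}|B_1|$. If this exceeds $|E_k\cup E_{k-1}|$, the ellipsoid contains a point where $\n v_k=\n v_{k-1}$, and \eqref{slow} gives $w_{v_k}(x_0)\le(1+\eta)W_{k-1}$. In view of \eqref{Ek},
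\[
W_k\le\max\{2^{N-\theta}W_{k-1},\ C2^{k(N-\theta)}\},
\]
and $W_k\le C2^{k(N-\theta)}$ follows by induction.

\medskip
By Step 2, $\{w_u>C2^{k\theta/\theta^\sharp}\}\subset E_k$ up to a null set. Hence \eqref{Ek} implies \eqref{wgoal}.
\end{proof}

\section{Optimality of the exponents}

The profile used below, and the idea of adding a charge carried by light segments, come from \cite{BIMM}. We spread the construction over a Cantor set, or repeat it at many scales. We shall use the following elementary fact. If $|\rho|(B_t(x))\le Ct^{N-\gamma}$ for all balls, then $|\varphi_j*\rho|_\infty\le C2^{j\gamma}$. If moreover $\rho\in L^{\theta_1}$ with $\theta_1\le q$, or $\rho$ is a finite measure and $\theta_1=1$, then
\begin{equation}\label{interp}
|\varphi_j*\rho|_q\le C2^{j\gamma(1-\theta_1/q)},\qquad\text{so}\quad\rho\in B^{\sigma-1}_{q,1}\ \text{ if }\ \gamma(1-\theta_1/q)<1-\sigma .
\end{equation}

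\begin{proof}[Proof of Theorem \ref{thm:sharp}]
Write $x=(x',x_N)\in\R^{N-1}\times\R$.

\step{1} The basic solution. Let $1<\gamma<N-1$ and $0<\e<\min\{1,\gamma-1\}$. Let $K\subset\R^{N-1}$ be a self-similar product Cantor set of dimension $N-1-\gamma$. Its natural probability measure $\mathfrak m$ satisfies $\mathfrak m(B_t)\le Ct^{N-1-\gamma}$. Let $d$ be a regularized distance from $K$ \cite[Ch.~VI]{St}, so that $d\simeq\operatorname{dist}(\cdot,K)$, $|\n d|\le C$ and $|D^2d|\le C/d$. Then $|\{d<t\}|\simeq t^\gamma$ for $t\le1$, and $\int_{B_t}d^{-\beta}dx'\le Ct^{N-1-\beta}$ for all balls when $0\le\beta<\gamma$.

Choose $f\in C_c^2(\R)$ with $f'=1$ on $[-1,1]$, $|f'|<1$ elsewhere, and $f'(s)=1-(|s|-1)^{2/\e}$ for $|s|$ slightly larger than $1$. Then $|f''|\le C(1-f'^2)^{1-\e/2}$. With $\zeta(t)=(1-t^2)_+^3$, define
\[
u(x)=f(x_N)\,\zeta(c_0d(x')).
\]
Since $\zeta'^2\le36(1-\zeta^2)$, for $c_0$ small we have $1-|\n u|^2\ge\frac12(1-f'^2\zeta^2)$. So $u\in\X$ and, on its support,
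\[
w_u^{-2}\ge C^{-1}\max\{1-f'^2,d^2\},\qquad\text{while}\quad w_u\ge(Cd)^{-1}\ \text{ if }|x_N|\le1 .
\]
Off $K\times\R$ we have $|\n_{x'}u|+|\n_{x'}\partial_Nu|\le Cd$ and $|D^2u|\le C$. There the function $\rho_u:=-w_u\Delta u-w_u^3D^2u(\n u,\n u)$ satisfies
\begin{equation}\label{rhou}
|\rho_u|\le Cw_u+Cw_u^3(d^2+|f''|)\le Cd^{-1-\e},\qquad\text{whence}\quad\int_{B_t(x)}|\rho_u|\le Ct^{N-1-\e}.
\end{equation}
The field $a(\n u)$ is integrable and its $x'$-components are bounded. Cutting off a test function in $\{d<t\}$ therefore produces an error $O(t^{\gamma-1})+o(1)$. Thus $u$ is a weak solution, and hence the minimizer, for the charge $\rho_u$.

\step{2} Proof of (i). Let $0\le\chi\in C_c^\infty(-1,1)$, $\chi\ne0$, and let $\mu=-\chi'(x_N)\,d\mathfrak m(x')\,dx_N$. For $\psi\in\X$,
\[
\langle\mu,\psi\rangle=\iint\chi\,\partial_N\psi\,dx_N\,d\mathfrak m\le\int\chi\,dx_N=\langle\mu,u\rangle .
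\]
So $u$ also minimizes $I_\rho$ for $\rho=\rho_u+\mu$. It is not a weak solution for this charge, because $\mu\ne0$. We have $|\rho|(B_t)\le Ct^{N-\gamma}$. Since $\sigma<1/q$, \eqref{interp} with $\theta_1=1$ applies when $\gamma$ is close to $1$.

\step{3} Proof of (ii). Fix $\theta_1\in(\theta,N)$ so close to $\theta$ that $\theta_1^\sharp<b$, that $\theta_1<N-1$ if $\theta<N-1$, and that $\theta_1<q$ if $\sigma<1$. By \eqref{interp} it suffices to find, for all small $\e$, a compactly supported $\rho\in L^{\theta_1}$ with $|\rho|(B_t)\le Ct^{N-1-\e}$ and $w_{u_\rho}\notin L^b_{loc}$.

If $\theta<N-1$, take $\theta_1(1+\e)<\gamma<\min\{b,N-1\}$. Then $\rho=\rho_u$ has these properties.

If $\theta\ge N-1$, we repeat Step 1 with $d=(|x'|^2+\delta^2)^{1/2}$, $0<\delta\le1$. The bounds on $w_u$ and \eqref{rhou} hold uniformly in $\delta$. Put $U_\delta=\ell u(\cdot/\ell)$ with $\ell=\delta^\beta$, and let $\rho_\delta$ be its charge. Then $|\rho_\delta|(B_t)\le C\ell^\e t^{N-1-\e}$, $|a(\n U_\delta)|_1\le C\ell^N$, and
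\[
|\rho_\delta|_{\theta_1}^{\theta_1}\le C\delta^{\beta(N-\theta_1)+N-1-\theta_1(1+\e)},\qquad\int_{\operatorname{supp}U_\delta}w_{U_\delta}^b\ge C^{-1}\delta^{\beta N+N-1-b}.
\]
The number $\beta_0=\frac{\theta_1+1-N}{N-\theta_1}>0$ satisfies $\beta_0N+N-1=\theta_1^\sharp<b$. For $\beta$ slightly larger than $\beta_0$ and $\e$ small, the first exponent is positive and the second is negative. We add translates of the $U_\delta$, $\delta=2^{-i}$, with disjoint supports in a fixed ball. The sum is a weak solution whose charge has the required properties.

\step{4} Proof of (iii). Let $u$ be compactly supported, smooth off the origin, and equal to $c\,x_1\sin\log\log(1/|x|)$ near it, with $|\n u|_\infty\le\frac12$. Then $u\in W^{2,N}\setminus C^1$, and $u=u_\rho$ for $\rho=-\dv a(\n u)\in L^N$. As $q\ge N$, Sobolev's embedding gives $\rho\in W^{N/q-1,q}$.
\end{proof}

\appendix
\section{A variant of Campanato's lemma}

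The argument below is the classical one of Campanato \cite{Ca}, written for a general modulus. For $k\in\{1,2\}$ and a ball $B$, let $e_k(B)=\inf_P(\fint_B|\n\phi-P|^2)^{1/2}$, where $P$ ranges over vector polynomials of degree less than $k$.

\begin{lemma}\label{lem:camp}
There are $\delta_0,C>0$, depending only on $N$, with the following property. Let $k\in\{1,2\}$ and $\beta=k-\frac14$. Let $m\ge0$ be measurable, and let $\phi\in C^1(B_1)$ with $|\n\phi|\le\Lambda$. Suppose that for each ball $B\subset B_1$, of radius $t$, there is a constant symmetric matrix $\frac12I\le A\le2I$ such that
\[
\|\dv(A\n\phi)\|_{-1,B}\le m(t)+\delta_0\,e_k(B).
\]
Then, whenever $z,z+ky\in B_{1/2}$ and $|y|\le s\le1$,
\[
|\tau_y^k\n\phi(z)|\le C\Lambda s^\beta+C\int_0^1\min\{1,(s/t)^\beta\}\,m(t)\,\frac{dt}t .
\]
\end{lemma}

\begin{proof}
We may assume $s\le\frac1{32}$. Let $z'\in B_{3/4}$, $t\le\frac14$, $B=B_t(z')$ and $e(t)=e_k(B)$. Let $\psi\in\phi+H_0^1(B)$ solve $\dv(A\n\psi)=0$. Then $(\fint_B|\n\phi-\n\psi|^2)^{1/2}\le2\|\dv(A\n\phi)\|_{-1,B}$. For each $P$ of degree less than $k$, the components of $\n\psi-P$ solve the same constant coefficient equation. Interior estimates give, for $\tau\le\frac12$,
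\[
e(\tau t)\le C\tau^ke(t)+C\tau^{-N/2}\big(m(t)+\delta_0e(t)\big).
\]
We choose $\tau$, and then $\delta_0$, so that $e(\tau t)\le\tau^\beta e(t)+Cm(t)$. We iterate this inequality and average over the radius, using $e(t)\le Ce(t')$ for $t\le t'\le2t$. This yields
\[
e(t)\le\mathcal M(t):=C\Lambda t^\beta+C\int_t^1(t/t')^\beta m(t')\,\frac{dt'}{t'}\qquad\text{for }t\le\tfrac18 .
\]
Let $P$ be the optimal polynomial on $B_{4s}(z)$, and let $z'$ be one of the points $z,\dots,z+ky$. Consider the chain $B_{4s}(z)\supset B_s(z')\supset B_{s/2}(z')\supset\cdots$. The optimal polynomials of two consecutive balls differ at $z'$ by at most $Ce_k$ of the larger ball. By continuity, their values at $z'$ tend to $\n\phi(z')$. Hence
\[
|\n\phi(z')-P(z')|\le C\sum_{i\ge0}\mathcal M(2^{2-i}s).
\]
This sum is bounded by the right-hand side of the statement, and $\tau_y^kP=0$.
\end{proof}

\end{document}
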